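\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ofM}{\overline{\mathfrak M}}
\newcommand{\oM}{\overline M}
\newcommand{\fF}{\mathfrak F}
\newcommand{\sO}{\mathscr O}
\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sK}{\mathscr K}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\spe}{sp}

\title{Smooth fibrations deform in the large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth fibration of a canonically polarized manifold is inherited by every manifold in the same connected component of the moduli space of such manifolds. Nothing is assumed about the dimension or the topology of the base and the fibers. For fibrations over curves of genus at least two, with arbitrary fibers, we show that the deformation may even pass through singular stable varieties.
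\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\ofM$ be the moduli stack of complex stable varieties, and let $\fM\subset\ofM$ be the open substack of canonically polarized manifolds. To describe a connected component of either stack, one looks for a geometric structure shared by all its members. A product decomposition is such a structure, by a theorem of Bhatt, Ho, Patakfalvi and Schnell \cite{BHPS}. For fibrations with stable base and fibers, Patakfalvi \cite{Pat} proved the local half of the corresponding statement: they extend uniquely to small deformations. The global half fails in that generality, already for smooth surfaces (Example \ref{ex:cusp}). Our main result is that it holds on $\fM$ for all smooth fibrations.

By a \emph{smooth fibration} of a projective manifold $X$ we mean a smooth surjective morphism $f\colon X\to Y$ with connected fibers, where $Y$ is projective and $0<\dim Y<\dim X$. Fibrations that differ by an isomorphism of their targets are identified.

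\begin{thm}\label{thm:families}
Let $X\to S$ be a smooth family of canonically polarized manifolds over a connected scheme of finite type over $\bC$. Let $f$ be a smooth fibration of one fiber $X_s$. Then there are a connected finite \'etale cover $(S',s')\to(S,s)$ and a factorization
\[
X\times_SS'\longrightarrow Y'\longrightarrow S'
\]
into smooth projective morphisms with connected fibers, which restricts to $f$ over $s'$. Given $(S',s')$, the factorization is unique.
\end{thm}

To phrase this in terms of moduli, let $\fF$ be the stack of canonically polarized manifolds equipped with a smooth fibration (see Section \ref{sec:moduli}).

\begin{thm}\label{thm:main}
The forgetful morphism $F\colon\fF\to\fM$ is finite and \'etale.
\end{thm}

\'Etaleness is Patakfalvi's theorem. What we prove is finiteness.

\begin{cor}
All manifolds in a connected component of $\fM$ have the same number of smooth fibrations. These can be matched so that the bases of corresponding fibrations are deformation equivalent, and so are the fibers.
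\end{cor}

For surfaces, a smooth fibration is a Kodaira fibration or a fiber bundle. In that case invariance under deformation in the large goes back to Jost and Yau \cite{JY}, following work of Kas \cite{Kas}; see \cite{Ca2} for a survey. More generally, by results of Siu, Beauville and Catanese, topology detects fibrations over curves of genus at least two and over varieties of Albanese general type \cite{Ca1}. These arguments find the base through its fundamental group or its one-forms, so they do not apply to an arbitrary base. In higher dimension there is also a second problem. Even if a limit morphism exists, its critical locus may have positive dimension, and then an Euler characteristic count does not show that it is smooth. The deformation theoretic results of \cite{Pat}, like the recent ones for Calabi--Yau varieties in \cite{B+}, concern small deformations.

Our second result concerns the connected components of $\ofM$. Such a component may join different components of $\fM$, possibly through non-smoothable varieties. Topological arguments are then unavailable, since the fibers of a stable family need not be homeomorphic. Nevertheless, the Siu--Beauville--Catanese invariants below do not change.

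\begin{thm}\label{thm:pencils}
Let $X$ and $X'$ be canonically polarized manifolds in the same connected component of $\ofM$. For every $b\ge2$, they have the same number of surjective morphisms with connected fibers onto smooth curves of genus $b$, counted up to isomorphism of the target. They also have the same Albanese dimension.
\end{thm}

We do not know whether Theorem \ref{thm:families} has a similar extension across the boundary of $\ofM$, and we do not describe the singular limits of smooth fibrations.

Two statements used in the proof of Theorem \ref{thm:main} can be formulated independently. The first is a maximum principle. Write $\Delta$ for the unit disc.

\begin{thm}\label{thm:max}
For every $n\ge1$ there is a constant $C_n$ with the following property. Let $W\to\Delta$ be a smooth projective family of $n$-dimensional manifolds, let $s\in H^0(W,\omega_{W/\Delta}^m)$ with $m\geq 1$, and put $h_s(z)=\int_{W_z}|s|^{2/m}$. Then
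\[
\sup_{|z|<1}h_s(z)\le C_n\sup_{1/2<|z|<1}h_s(z).
\]
\end{thm}

The second says that critical points cannot be deformed away.

\begin{thm}\label{thm:smooth}
Let $X$ and $Y$ be smooth projective families of manifolds over a smooth pointed curve $(T,0)$. Let $f\colon X\to Y$ be a $T$-morphism such that $\omega_X$ is $f$-ample. If $f_t$ is smooth for all $t\ne0$, then $f$ is smooth.
\end{thm}

\subsection{Idea of the proof and organization}

Let $X\to T$ be a family of canonically polarized manifolds over a curve, with a smooth fibration $X^\circ\to Y^\circ$ over $T\setminus\{0\}$. To each point of $X^\circ$ we attach the moduli point of the fiber through it. Theorem \ref{thm:max} shows that this map extends to all of $X$. It follows that $X$ is a relative log canonical model over the moduli space of the fibers.

A second such model is obtained by first taking the relative canonical model of the base, and then the twisted stable family over it, in the spirit of Abramovich and Vistoli \cite{AV}. The two models must agree, and this produces the limit fibration. Purity of the branch locus removes the twisting, and Theorem \ref{thm:smooth} removes the singular fibers.

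The proof of Theorem \ref{thm:max} starts from the cyclic cover construction of Viehweg and Zuo \cite{VZ1,VZ2}. It uses iterated Kodaira--Spencer maps in an Ahlfors--Schwarz argument, as do \cite{VZ2,TY}. The proof of Theorem \ref{thm:smooth} combines Akizuki--Nakano vanishing with a Koszul complex on a cotangent bundle. These two tools come from the work of Zhang \cite{Zh} and of Popa and Schnell \cite{PS1} on zeros of one-forms. Theorem \ref{thm:pencils} follows by applying the base change theorem of \cite{DJ,KK} to the torsion points of the Green--Lazarsfeld locus.

Section \ref{sec:moduli} sets up the moduli spaces. Section \ref{sec:degeneration} proves Theorem \ref{thm:max} and the extension of moduli maps, and Section \ref{sec:vanishing} proves Theorem \ref{thm:smooth}. The main theorem is proved in Section \ref{sec:proof}. Section \ref{sec:pencils}, which is independent of the others, proves Theorem \ref{thm:pencils}.

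\subsection{Notation}

We work over $\bC$. A \emph{manifold} is a smooth connected projective variety, and it is \emph{canonically polarized} if its canonical bundle is ample. A \emph{stable family} is a flat projective family of stable varieties satisfying Koll\'ar's condition, as in \cite{Pat,Ko}. We abbreviate log canonical by \emph{lc}. Singularities of Deligne--Mumford stacks are defined on \'etale charts. The cohomology sheaves of a complex are denoted by $\mathscr H^i$.

\section{The moduli spaces and the forgetful map}\label{sec:moduli}

\subsection{The moduli spaces}

Let $\ofM_h\subset\ofM$ be the part with Hilbert function $h$, and let $\oM_h$ be its coarse space. We use two standard facts.

\begin{enumerate}
\item[(M1)] The stack $\ofM_h$ is proper and Deligne--Mumford. For sufficiently divisible $m$, the sheaf $\omega^{[m]}$ on the universal family is invertible, and its direct image is a nonzero vector bundle compatible with base change. A power of the determinant $\lambda$ of this bundle descends to an ample line bundle on $\oM_h$ \cite{Ko,Fu,KP}.
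\item[(M2)] Fiber powers of stable families are stable. If $(Y,B)$ is lc and $g\colon X\to Y$ is a stable family with smooth general fiber, then $X$ is normal and $(X,g^*B)$ is lc \cite[Section 2]{Pat}.
\end{enumerate}

An object of $\fF$ over $S$ is a diagram $X\to Y\to S$ in which both arrows are smooth families of canonically polarized manifolds of positive dimension. This is an open substack of Patakfalvi's stack of stable fibrations. By \cite[Section 2 and Theorem 1.2]{Pat}, it is a Deligne--Mumford stack locally of finite type, the composite $X\to S$ belongs to $\fM$, and the resulting morphism $F\colon\fF\to\fM$ is \'etale.

\subsection{First properties of $F$}

The next lemma shows that the fiber of $F$ over $[X]$ is the set of all smooth fibrations of $X$.

\begin{lem}\label{lem:basic}
Let $X$ be a canonically polarized manifold.
\begin{enumerate}
\item The base and the fibers of any smooth fibration of $X$ are canonically polarized.
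\item $X$ has only finitely many smooth fibrations.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f\colon X\to Y$ be a smooth fibration with fiber $G$, and put $n=\dim G$, $d=\dim Y$.

(1) The statement for $G$ is adjunction. The base is of general type by \cite[Theorem A]{PS2}; see also \cite{Par}. Let $u\colon\bP^1\to Y$ be nonconstant. The pullback of $f$ by $u$ is isotrivial by \cite{VZ1}. It is then a product, as the fibers have finite automorphism groups and $\bP^1$ is simply connected. A constant section gives a lift $\tilde u\colon\bP^1\to X$ with $\deg\tilde u^*K_{X/Y}=0$. Hence $\deg u^*K_Y=\deg\tilde u^*K_X>0$.

By the cone theorem $K_Y$ is nef, and being big it is semiample. The exceptional locus of the morphism it defines is covered by $K_Y$-trivial rational curves \cite{Kaw}, so it is empty. Thus $K_Y$ is ample.

(2) Since $K_{X/Y}$ is nef \cite{Fu}, we have
\[
K_X^{n+d}\ge K_{X/Y}^n\cdot(f^*K_Y)^d\ge K_X^n\cdot G.
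\]
So the fibers of all smooth fibrations lie in finitely many connected components of the Chow variety of $X$. Suppose the fibers $G'$ of another smooth fibration $f'$ lie in the same component as $G$. Then $G'\cdot f^*K_Y\cdot K_X^{n-1}=0$, so $f$ contracts every $G'$. As $\dim G'=n$, the two fibrations coincide.
\end{proof}

\begin{lem}\label{lem:separated}
The morphism $F$ is representable and separated.
\end{lem}

\begin{proof}
Since $X\to Y$ is faithfully flat, an automorphism of $(X\to Y\to S)$ is determined by its action on $X$. This gives representability. The diagonal of $F$ is an open immersion of locally noetherian stacks, hence quasi-compact, so we may use the valuative criterion.

Let $X\to Y$ and $X\to Y'$ be objects of $\fF$ over a discrete valuation ring $R$ that agree over its fraction field. Then $X\times_YX$ and $X\times_{Y'}X$ are $R$-flat closed subschemes of $X\times_RX$ with the same generic fiber. They are therefore equal, and so are the quotients $Y$ and $Y'$ of $X$ by these equivalence relations.
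\end{proof}

\subsection{Twisted extensions}

\begin{lem}\label{lem:twist}
Let $V$ be a normal variety. Consider a stable family over a dense open set $U\subset V$ whose moduli map extends to a morphism $V\to\oM_h$. Then the family extends to a stable family over a normal separated Deligne--Mumford stack $\mathscr V\supset U$ with coarse space $V$. Moreover, $\mathscr V\to V$ is an isomorphism over every open set $V_1\supset U$ to which the family extends as a stable family.
\end{lem}

\begin{proof}
The family gives a representable morphism $U\to V\times_{\oM_h}\ofM_h$. Let $\mathscr V$ be the normalization of the target in $U$. It maps to $\ofM_h$, so it carries a stable family.

An extension over $V_1$ gives a section $V_1\to V_1\times_{\oM_h}\ofM_h$. This section is finite, because $\ofM_h$ has finite diagonal. As $V_1$ is normal, it is the part of $\mathscr V$ lying over $V_1$. In particular $\mathscr V\to V$ is birational. It is also proper and quasi-finite, so the normal variety $V$ is the coarse space of $\mathscr V$.
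\end{proof}

\section{Degeneration of smooth families}\label{sec:degeneration}

\subsection{The maximum principle}

\begin{proof}[Proof of Theorem \ref{thm:max}]
We may assume that $s\ne0$. We work over the disc $\Delta'=\{|z|<0.9\}$.

\emph{Step 1: a variation of Hodge structure.} In the total space of $\omega_{W/\Delta}$, take an irreducible component of the locus of $m$-th roots of $s$. Let $Z$ be a projective resolution of it over a neighborhood of the closure of $\Delta'$. We get a generically finite morphism $p\colon Z\to W$ and a section $\sigma$ of $p^*\omega_{W/\Delta}$ with $\sigma^m=p^*s$. The morphism $Z\to\Delta'$ is smooth outside a finite set $A\subset\Delta'$. Fix a K\"ahler metric on $Z$ whose restrictions to the fibers represent a relatively ample class.

Let $E^{n-k,k}$ be the Hodge bundles of the primitive $n$-th cohomology of the fibers over $\Delta'\setminus A$, with their Hodge metrics. Let $\theta\colon E^{n-k,k}\to E^{n-k-1,k+1}$ be the Higgs field contracted with $\partial_z$. The section $\sigma$ defines a holomorphic section $\sigma_0$ of $E^{n,0}$. Put
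\[
\sigma_k=\theta^k\sigma_0,\qquad H_k=\|\sigma_k\|^2 .
\]
Then $H_0$ is a positive constant multiple of $h_s$, and $H_{n+1}=0$.

\emph{Step 2: the functions $H_k$ are bounded near $A$.} This is where the smoothness of $W\to\Delta$ is used. Pullback of forms followed by multiplication by $\sigma$ gives maps
\[
p^*(\Omega_W^j\otimes\omega_{W/\Delta}^{-1})\longrightarrow\Omega^j_Z
\]
that commute with $dz\wedge$. Away from $A$ they therefore map the sequence
\[
0\to dz\wedge\Omega^{j-1}_{W/\Delta}\to\Omega_W^j\to\Omega^j_{W/\Delta}\to0,
\]
twisted by $\omega_{W/\Delta}^{-1}$, to the corresponding untwisted sequence on $Z$. The connecting maps of the latter define $\theta$. Hence $\sigma_k(z)$ is the image of the class in $H^k(W_z,\Omega^{n-k}_{W_z}\otimes\omega_{W_z}^{-1})$ obtained from $1\in H^0(W_z,\sO_{W_z})$ by applying $k$ connecting maps.

Choose a $C^\infty$ lift $v$ of $\partial_z$ to $W$ of type $(1,0)$. Up to sign, the connecting maps on $W$ are given by contraction with $\bar\partial v$. So the classes just described are represented by a $C^\infty$ form defined on all of $W$. It follows that there is a $C^\infty$ form $\beta_k$ on all of $Z$ whose restriction to $Z_z$ is a Dolbeault representative of $\sigma_k(z)$ for every $z\notin A$.

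Up to a constant, the Hodge norm of a primitive class is the $L^2$ norm of its harmonic representative. This is at most the $L^2$ norm of $\beta_k|_{Z_z}$. The volume of $Z_z$ is constant, so $H_k$ is bounded.

\emph{Step 3: a differential inequality.} Write $L=\partial_z\partial_{\bar z}$. Griffiths' curvature formula \cite{Gr} gives
\[
L\log\|e\|^2\ge\frac{\|\theta^*e\|^2-\|\theta e\|^2}{\|e\|^2}
\]
for any nonvanishing holomorphic section $e$ of a Hodge bundle. For $k\ge1$ we also have $\|\theta^*\sigma_k\|\,\|\sigma_{k-1}\|\ge|\langle\sigma_k,\theta\sigma_{k-1}\rangle|=H_k$. So wherever $H_k>0$,
\begin{equation}\label{eq:toda}
L\log H_k\ge\frac{H_k}{H_{k-1}}-\frac{H_{k+1}}{H_k},
\end{equation}
with the first term on the right omitted when $k=0$.

Let $P$ be a polynomial with zero set $A$ and $|P|\le1$ on $\Delta$. Replace every $H_k$ by $|P|^\varepsilon H_k$, where $\varepsilon>0$. This preserves \eqref{eq:toda}. By Step 2, the new functions are continuous on $\Delta'$ and vanish on $A$. Let $M$ be the supremum of the new $H_0$ on $\{1/2<|z|<0.9\}$. It suffices to prove $H_0\le C_nM$ on $\{|z|\le2/3\}$, with $C_n\geq 1$. The theorem then follows by letting $\varepsilon\to0$ and using the continuity of $h_s$.

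\emph{Step 4: bounds on the circle $|z|=2/3$.} Fix $a$ on this circle. Put $\rho=1/8$ and $\psi(z)=(\rho^2-|z-a|^2)^2/\rho^2$, so that $L\log\psi=-2/\psi$. Let $b_k$ be the maximum of $\psi^kH_k$ on $\{|z-a|\le\rho\}$. Then $b_0\le M$.

If $k\ge1$ and $b_k>0$, the maximum is attained at an interior point outside $A$. There $L\log(\psi^kH_k)\le0$, and \eqref{eq:toda} yields
\[
\frac{b_k}{b_{k-1}}\le\frac{\psi H_k}{H_{k-1}}\le2k+\frac{\psi H_{k+1}}{H_k}\le2k+\frac{b_{k+1}}{b_k}.
\]
Since $b_{n+1}=0$, descending induction gives $b_k\le n(n+1)b_{k-1}$. Since $\psi(a)=1/64$, we obtain
\[
H_k(a)\le C'M\quad\text{for all }k,\qquad C'=(64n(n+1))^n.
\]

\emph{Step 5: the interior.} Let $c_k$ be the maximum of $e^{|z|^2}H_k$ on $\{|z|\le2/3\}$. Suppose that $c_k>0$ is attained at an interior point. At that point \eqref{eq:toda} gives $0\ge1-H_{k+1}/H_k$, so $c_{k+1}\ge c_k$. As $c_0>0$ and $c_{n+1}=0$, there is a first $k\le n$ for which $c_k$ is attained on the boundary circle. By Step 4, $c_0\le c_k\le3C'M$.
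\end{proof}

\subsection{Extension of moduli maps}

For families of curves, the following statement is a consequence of the extension theorem of de Jong and Oort \cite{dJO}.

\begin{prop}\label{prop:extension}
Let $V$ be a smooth variety and $D\subset V$ a smooth divisor. The moduli map of a smooth family of canonically polarized manifolds over $V\setminus D$ extends to a morphism $V\to\oM_h$.
\end{prop}

\begin{proof}
For $\dim V=1$ this is properness, so assume $\dim V\ge2$. Choose $m$ and $\lambda$ as in (M1). The question is local on $V$, and line bundles on $V\setminus D$ extend to $V$. So we may assume that $D$ is irreducible with equation $t=0$, and that $\lambda$ has a nowhere vanishing section $e$ on $V\setminus D$.

\emph{Step 1: reduction to an inequality of divisors.} Let $\nu\colon V^\flat\to V$ be the normalization of the closure of the graph of the moduli map in $V\times\oM_h$. On $V^\flat$ the bundle $\lambda$ extends to a $\nu$-ample $\bQ$-line bundle. Let $G$ be the divisor of its rational section $e$, and let $a\in\bQ$ be the coefficient in $G$ of the strict transform of $D$. Then $G-a\nu^*D$ is $\nu$-ample and $\nu$-exceptional. By the negativity lemma \cite[Lemma 3.39]{KM}, it is $\le0$. We will show that
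\begin{equation}\label{eq:effective}
G\ge a\nu^*D.
\end{equation}
Then the zero divisor is $\nu$-ample, so $\nu$ is finite and hence an isomorphism.

\emph{Step 2: fiber integrals on a stable model.} By Lemma \ref{lem:twist} and \cite[Theorem 16.6]{LMB}, there is a finite surjection $V'\to V^\flat$, with $V'$ normal, over which the pulled back family extends to a stable family. Let $D'$ be the reduced preimage of $D$. Let $r$ be the rank of the vector bundle in (M1), and let $g\colon W\to V'$ be the $r$-th fiber power of the stable family. Denote its relative dimension by $l$.

As in Viehweg's fiber product trick, $\lambda$ is a direct summand of $g_*\omega^{[m]}_{W/V'}$. A local section $s$ of $\lambda$ thus defines a function $h_s$ off $D'$, as in Theorem \ref{thm:max}. In the same way, $e$ defines a function $h_e$ on $V\setminus D$. We claim that there is a proper closed subset $\Sigma\subset D$ such that the following hold whenever $s$ generates $\lambda$ near a point $y\in D'$.
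\begin{enumerate}
\item[(i)] $h_s$ is bounded below by a positive constant near $y$.
\item[(ii)] If $y$ does not lie over $\Sigma$, then $h_s=O(|\log|t||^l)$ near $y$.
\end{enumerate}

For (i), note that $s$ is not identically zero on the reduced fiber $W_y$. So it is nonzero at some point of $W_y$ where $g$ is smooth. Integrating over a product neighborhood of this point gives the bound.

For (ii), choose $\Sigma$ so that over its complement $\nu$ is an isomorphism and $V'$ and $D'$ are smooth. Over this open set take a log resolution of $(W,g^*D')$ that is an isomorphism away from $g^{-1}(D')$. Enlarge $\Sigma$ so that all strata of the reduced preimage of $D'$ on the resolution are smooth over $D'$. The pair $(W,g^*D')$ is lc by (M2). Hence $s$ pulls back to a regular section of the $m$-th power of the relative log canonical bundle of the resolution. In suitable local coordinates, the map from the resolution to $V'$ is
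\[
(x_0,\dots,x_l,w)\longmapsto(x_0^{a_0}\cdots x_j^{a_j},w).
\]
On the fibers, $|s|^{2/m}$ is bounded by a constant times
\[
\Bigl|\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_j}{x_j}\wedge dx_{j+1}\wedge\dots\wedge dx_l\Bigr|^2 .
\]
The integral of this over a fiber in a bounded polydisc is $O(|\log|t||^j)$. This proves (ii).

\emph{Step 3: proof of \eqref{eq:effective}.} Near $y\in D'$ write $e=us$. The divisor of $u$ is the pullback of $G$, and $h_e=|u|^{2/m}h_s$. Over $V\setminus\Sigma$ we have $G=aD$. So by (ii),
\begin{equation}\label{eq:growth}
h_e=O\bigl(|t|^{2a/m}\,|\log|t||^l\bigr)
\end{equation}
near every point of $D\setminus\Sigma$.

Now let $x\in D$ be arbitrary. Choose analytic coordinates $(z,w,t)$ centered at $x$, with $z$ a single coordinate, such that the $z$-axis is not contained in $\Sigma$. After rescaling $z$, the disc $\{|z|\le1,\ w=0,\ t=0\}$ lies in the chart and meets $\Sigma$ at most in $x$. For small $\delta$, the estimate \eqref{eq:growth} then holds uniformly on
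\[
\{1/2\le|z|\le1,\ |w|<\delta,\ 0<|t|<\delta\}.
\]
The family is smooth over each disc on which $w$ and $t\ne0$ are fixed. Applying Theorem \ref{thm:max} to these discs shows that \eqref{eq:growth} holds near $x$.

Together with (i), this gives $|u|^{2/m}=O(|t|^{2a/m}|\log|t||^l)$ near every point of $D'$. Therefore $\operatorname{div}(u)\ge a\operatorname{div}(t)$, which is \eqref{eq:effective}.
\end{proof}

\section{Vanishing and smoothness}\label{sec:vanishing}

We use the notation of Theorem \ref{thm:smooth}, with $N=\dim X_t$ and $d=\dim Y_t\geq 1$.

\begin{lem}\label{lem:nakano}
If $L$ is an $f$-ample line bundle on $X$, then $R^qf_*(\Omega^p_{X/T}\otimes L)=0$ for $p+q>N$.
\end{lem}

\begin{proof}
Fix $t\in T$, and let $A$ be a sufficiently high power of an ample line bundle on $Y_t$. Then $L_t\otimes f_t^*A$ is ample. By Serre vanishing, the sheaf $R^qf_{t*}(\Omega^p_{X_t}\otimes L_t)\otimes A$ is globally generated, and its space of sections is $H^q(X_t,\Omega^p_{X_t}\otimes L_t\otimes f_t^*A)$. This space is zero by the Akizuki--Nakano theorem. Hence $R^qf_{t*}(\Omega^p_{X_t}\otimes L_t)=0$.

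It follows that a uniformizer at $t$ acts surjectively on $R^qf_*(\Omega^p_{X/T}\otimes L)$. By Nakayama's lemma this sheaf vanishes along $Y_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Let $Q$ be the total space of $\Omega_{Y/T}$ with the zero section removed. It is smooth of dimension $2d+1$. Let $\phi\colon X_Q=X\times_YQ\to Q$ be the projection, and let $\Omega$ be the pullback of $\Omega_{X/T}$ to $X_Q$. Pulling back the tautological covector by $f$ gives a section $\alpha$ of $\Omega$. Let $\Lambda$ be its zero scheme. We must show that $\Lambda$ is empty. By assumption, $\Lambda$ lies over $0\in T$.

\emph{Step 1: $\phi(\Lambda)$ has codimension at least $d+1$ in $Q$.} Let $\Lambda_1$ be an irreducible component of $\Lambda$. Let $Z\subset X_0$ be the closure of its image, and put $B=f(Z)$. For a general point $(x,\xi)\in\Lambda_1$, generic smoothness gives $T_{f(x)}B=df(T_xZ)$. So $\xi$ annihilates $T_{f(x)}B$. Thus $\phi(\Lambda_1)$ lies in the conormal variety of $B\subset Y_0$, which has dimension $d$.

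\emph{Step 2: the Koszul complex.} Contraction with $\alpha$ defines a complex
\[
\sK=\bigl[\textstyle\bigwedge^N\Omega^\vee\to\dots\to\Omega^\vee\to\sO_{X_Q}\bigr]
\]
in degrees $-N,\dots,0$, which is exact off $\Lambda$. So $P=R\phi_*\sK$ is a perfect complex on $Q$ supported on $\phi(\Lambda)$. By Grothendieck duality, its dual is
\[
P^\vee\cong R\phi_*(\sK^\vee\otimes\omega_{X/Y})[N-d],
\]
where $\omega_{X/Y}=\omega_X\otimes f^*\omega_Y^{-1}$ is pulled back to $X_Q$. The term of $\sK^\vee$ in degree $p$ is $\bigwedge^p\Omega$. By Lemma \ref{lem:nakano} and flat base change, $R^i\phi_*(\sK^\vee\otimes\omega_{X/Y})=0$ for $i>N$. That is,
\[
\mathscr H^b(P^\vee)=0\quad\text{for }b>d .
\]
Since $Q$ is smooth, Step 1 gives
\[
\mathscr Ext^a(\mathscr H^b(P^\vee),\sO_Q)=0\quad\text{for }a\le d.
\]
The spectral sequence $\mathscr Ext^a(\mathscr H^b(P^\vee),\sO_Q)\Rightarrow\mathscr H^{a-b}(P)$ now shows that $\mathscr H^0(P)=0$.

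\emph{Step 3: conclusion.} The morphisms of complexes $\sO_{X_Q}\to\sK\to\sO_\Lambda$ show that the ring homomorphism $\sO_Q\to\phi_*\sO_\Lambda$ factors, as a map of sheaves, through $\mathscr H^0(P)=0$. Hence $\Lambda$ is empty.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{prop}\label{prop:limit}
Let $X\to T$ be a smooth family of canonically polarized manifolds over a smooth pointed curve $(T,0)$. Let $X^\circ\to Y^\circ\to T^\circ$ be a lift to $\fF$ of its restriction to $T^\circ=T\setminus\{0\}$. After replacing $T$ by a neighborhood of a point over $0$ in a finite cover, this lift extends over $T$.
\end{prop}

\begin{proof}
Let $h$ be the Hilbert function of the fibers of $X^\circ\to Y^\circ$, and put $B=\oM_h\times T$. The moduli map makes $Y^\circ$, and hence $X^\circ$, a variety over $B$.

\emph{Step 1: a model of the base.} Compactify $Y^\circ$ to a projective $B$-scheme and apply semistable reduction. After base change we get a smooth variety $Y_1$, projective over $B$, which equals $Y^\circ$ over $T^\circ$ and has a reduced simple normal crossing fiber over $0$. Let $Y$ be the canonical model of $Y_1$ over $B$. It exists by \cite{BCHM}, and it equals $Y^\circ$ over $T^\circ$, because $K_{Y^\circ}$ is ample over $T^\circ$.

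The special fiber is pulled back from $T$, so adding it as a boundary does not change the model. Hence $Y_0$ is reduced, $(Y,Y_0)$ is lc, and $K_Y+Y_0$ is ample over $B$.

\emph{Step 2: a second model of $X^\circ$.} By Lemma \ref{lem:twist}, the family $X^\circ\to Y^\circ$ extends to a stable family $g\colon\sX\to\sY$, where $\sY$ is a normal stack with coarse space $Y$. Let $X'$ be the coarse space of $\sX$. Denote the reduced special fibers of $\sY$ and $X'$ by $\mathscr D$ and $D'$. The reduced special fiber of $\sX$ is $g^*\mathscr D$.

Both coarse moduli maps are isomorphisms over $T^\circ$. By the ramification formula, $K_{\sY}+\mathscr D$ is the pullback of $K_Y+Y_0$, and
\begin{equation}\label{eq:canonical}
K_{\sX}+g^*\mathscr D=K_{\sX/\sY}+g^*(K_{\sY}+\mathscr D)
\end{equation}
is the pullback of $K_{X'}+D'$. Using \cite[Proposition 5.20]{KM} and (M2), we see in turn that $(\sY,\mathscr D)$, $(\sX,g^*\mathscr D)$ and $(X',D')$ are lc.

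Let $\mathfrak U\to\ofM_h$ be the universal family. The morphism $\sX\to Y\times_{\oM_h}\mathfrak U$ is proper and quasi-finite. The divisor \eqref{eq:canonical} is the pullback of the sum of $K_Y+Y_0$ and $K_{\mathfrak U/\ofM_h}$, and this sum is ample over $B$. So $K_{X'}+D'$ is ample over $B$.

\emph{Step 3: $X\cong X'$.} Apply Proposition \ref{prop:extension} to the smooth divisor $X_0\subset X$ and the family $X^\circ\times_{Y^\circ}X^\circ\to X^\circ$. It shows that $X^\circ\to B$ extends to a morphism $X\to B$. The pair $(X,X_0)$ is lc. The divisor $K_X+X_0$ is ample over $T$, hence also over $B$.

Take a common log resolution of $(X,X_0)$ and $(X',D')$ that is an isomorphism over $T^\circ$, with its reduced special fiber as boundary. Both $X$ and $X'$ are log canonical models of this pair over $B$. Therefore $X\cong X'$. In particular, the fibration extends to a morphism $f\colon X\to Y$ whose fibers are connected and all have the same dimension.

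\emph{Step 4: $Y$ is smooth over $T$.} The fiber $Y_0$ is reduced and $X_0$ is smooth. By generic smoothness of $X_0\to Y_0$, the morphism $f$ is smooth over an open set $V\supset Y^\circ$ whose complement has codimension at least two in $Y$. Over $V$, the morphism $f$ is a stable family. By Lemma \ref{lem:twist}, $\sY\to Y$ is an isomorphism there. As $f$ is equidimensional, $\sX\to X$ is an isomorphism in codimension one.

Since $X$ is smooth and $\sX$ is normal, purity of the branch locus, applied to an \'etale chart, shows that $\sX\to X$ is \'etale. Thus $\sX$ is smooth over $T$. So is $\sY$, because $g$ is faithfully flat.

Near a point of its special fiber, write $\sY$ \'etale locally as $[U/\Gamma]$, where the finite stabilizer group $\Gamma$ fixes a point $u\in U$. The action is over $T$, and $U$ is smooth over $T$. Linearizing the action at $u$ shows that the fixed locus $U^\Gamma$ is smooth over $T$ at $u$. So it has points over $T^\circ$, where $\sY$ is a scheme. Hence $\Gamma$ is trivial, and $Y=\sY$ is smooth over $T$.

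\emph{Step 5: conclusion.} The variety $Y$ is projective over $T$, since $\oM_h$ is projective. By Theorem \ref{thm:smooth}, $f$ is smooth. By Lemma \ref{lem:basic}, the base and the fibers of $f_0$ are canonically polarized. So $X\to Y\to T$ is an object of $\fF$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:families}]
For a scheme $S$ of finite type mapping to $\fM$, put $E_S=\fF\times_{\fM}S$. By \cite{Pat} and Lemmas \ref{lem:basic} and \ref{lem:separated}, $E_S\to S$ is \'etale and separated, with finite fibers over closed points. In particular $E_S$ is a scheme. We must show that it is finite over $S$.

First let $S$ be a smooth connected curve. A connected component $C$ of $E_S$ is an open subset of the normalization $\overline C$ of $S$ in the function field of $C$. Suppose that $c\in\overline C\setminus C$. By Proposition \ref{prop:limit}, there is a dominant map from a smooth connected curve $(T,0)\to(C\cup\{c\},c)$ such that $T\setminus\{0\}\to C$ extends to $T\to E_S$. The extension lands in the component $C$. By separatedness of $\overline C$ it sends $0$ to $c$, a contradiction. So every component of $E_S$ is finite \'etale over $S$, and the cardinality of the fibers is constant.

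Now let $S$ be any connected scheme of finite type. Any two closed points are joined by a chain of curves, so all closed fibers of $E_S\to S$ have the same cardinality $k$. Over an \'etale neighborhood of a closed point, the $k$ points of the fiber extend to $k$ disjoint sections. Their images are open and contain all closed points. So $E_S$ is \'etale locally a disjoint union of $k$ copies of $S$. This proves Theorem \ref{thm:main}.

For Theorem \ref{thm:families}, take $S'$ to be the connected component of $E_S$ containing $s'=[f]$. Uniqueness holds because a section of a finite \'etale cover of a connected scheme is determined by its value at one point.
\end{proof}

The next example shows that smooth fibrations cannot be replaced by stable ones.

\begin{ex}\label{ex:cusp}
Let $C$ be a curve of genus at least two and $L$ a line bundle of large degree on it. The smooth members of $|L\boxtimes\sO(4)|$ on $C\times\bP^2$ are canonically polarized surfaces. Quartics that are not nodal curves occur in codimension two, so a general member is a stable family over $C$. By Bertini's theorem there is also a smooth member $X_0$ having a prescribed cuspidal quartic as a fiber. The Lefschetz theorem gives $H^1(X_0,\bC)=H^1(C,\bC)$, so $X_0\to C$ is its only fibration over a curve of positive genus. Thus $X_0$ has no fibration with stable base and fibers.
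\end{ex}

\begin{rem}
The main theorem extends to towers. Let $\fF_k$ be the stack of towers $X_k\to\dots\to X_1\to S$ of smooth families of canonically polarized manifolds of positive dimension. Forgetting $X_1$ gives a morphism $\fF_k\to\fF_{k-1}$, which is the base change of $F$ along the moduli map of $X_2\to S$. By induction, $\fF_k\to\fM$ is finite and \'etale.
\end{rem}

\section{Fibrations over curves and the boundary}\label{sec:pencils}

In this section we prove Theorem \ref{thm:pencils}. Stable varieties are Du Bois. For a flat projective family with Du Bois fibers, the higher direct images of the structure sheaf are locally free and commute with base change \cite{DJ,KK}.

For a stable variety $Z$ over an algebraically closed field of characteristic zero, put
\[
V(Z)=\{L\in\Pic^0(Z)\mid H^1(Z,L)\ne0\}.
\]
Let $\mathcal A(Z)$ be the set of those connected closed subgroups of $\Pic^0(Z)$ that are contained in $V(Z)$ and are maximal with this property.

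\begin{prop}\label{prop:tori}
Let $Z\to T$ be a stable family over a smooth connected curve, with geometric generic fiber $Z_\eta$. For every closed point $0\in T$ there is a dimension preserving bijection $\mathcal A(Z_\eta)\to\mathcal A(Z_0)$.
\end{prop}

\begin{proof}
Let $R$ be the henselization of $\sO_{T,0}$; we replace it by finite extensions when needed. The relative Picard functor of $Z_R$ is a group algebraic space, locally of finite type over $R$. In this proof, subgroups are closed and connected.

\emph{Step 1: specializing subgroups.} Let $A\subset\Pic^0(Z_\eta)$ be a subgroup, which we may assume to be defined over the fraction field of $R$. Its closure $\overline A$ in the relative Picard space is a flat group space over $R$. It is smooth, as the characteristic is zero. Let $\spe(A)$ be the identity component of its special fiber. Then $\dim\spe(A)=\dim A$. By semicontinuity, $A\subset V(Z_\eta)$ implies $\spe(A)\subset V(Z_0)$.

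\emph{Step 2: lifting subgroups.} By Kummer theory and proper base change, every torsion line bundle on $Z_0$ lifts uniquely to a torsion line bundle on $Z_R$. This gives a homomorphism $\ell\colon\Pic(Z_0)_{\rm tors}\to\Pic(Z_\eta)_{\rm tors}$. A lifted bundle is a direct summand of the structure sheaf of a finite \'etale cover, and this cover has Du Bois fibers. Therefore
\begin{equation}\label{eq:torsion}
h^1(Z_\eta,\ell(L))=h^1(Z_0,L).
\end{equation}

The variety $Z_0$ is seminormal, so $\Pic(Z_0\times\mathbb A^1)=\Pic(Z_0)$ \cite{Tr}. Hence $\Pic^0(Z_0)$ contains no additive group and is semiabelian. For any subgroup $B\subset\Pic^0(Z_0)$, the group $B_{\rm tors}$ is thus divisible and dense in $B$.

Let $B^\sharp$ be the Zariski closure of $\ell(B_{\rm tors})$. By divisibility, it is a connected subgroup of $\Pic^0(Z_\eta)$. By \eqref{eq:torsion}, $B\subset V(Z_0)$ implies $B^\sharp\subset V(Z_\eta)$.

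\emph{Step 3: comparison.} Both operations preserve inclusions. We claim that
\begin{equation}\label{eq:adjoint}
B\subset\spe(B^\sharp)\qquad\text{and}\qquad\spe(A)^\sharp=A .
\end{equation}
The first holds because the closure of $B^\sharp$ contains $B_{\rm tors}$. For the second, note that the kernel of multiplication by a positive integer on $\overline A$ is \'etale over $R$. So the torsion points of $\spe(A)$ lift inside $\overline A$, and $\spe(A)^\sharp\subset A$. The first relation gives $\dim\spe(A)^\sharp\ge\dim\spe(A)=\dim A$, so equality holds.

Let $A\in\mathcal A(Z_\eta)$, and suppose $\spe(A)\subset B\subset V(Z_0)$. Then $A\subset B^\sharp$, so $A=B^\sharp$ and $B\subset\spe(A)$. Thus $\spe$ maps $\mathcal A(Z_\eta)$ to $\mathcal A(Z_0)$, and it is injective by \eqref{eq:adjoint}. Finally, given $B\in\mathcal A(Z_0)$, choose $A\in\mathcal A(Z_\eta)$ containing $B^\sharp$. Then $B\subset\spe(A)$, so $B=\spe(A)$.
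\end{proof}

\begin{prop}\label{prop:cup}
In a stable family $\pi\colon Z\to T$ over a smooth connected curve, the rank of the cup product $\gamma_t\colon\bigwedge^kH^1(Z_t,\sO_{Z_t})\to H^k(Z_t,\sO_{Z_t})$ is independent of $t$.
\end{prop}

\begin{proof}
The $\gamma_t$ are the fibers of a map of vector bundles $\gamma\colon\bigwedge^kR^1\pi_*\sO_Z\to R^k\pi_*\sO_Z$. By semicontinuity, it suffices to show that for any point $0\in T$, every element of $\ker\gamma_0$ extends to a local holomorphic section of $\ker\gamma$.

Since $Z_0$ is Du Bois, $H^i(Z_0,\bC)\to H^i(Z_0,\sO_{Z_0})$ is the projection onto $\mathrm{Gr}_F^0$. The cup product $\bigwedge^kH^1(Z_0,\bC)\to H^k(Z_0,\bC)$ is a morphism of mixed Hodge structures, and $\mathrm{Gr}^0_F$ is exact. So its kernel surjects onto $\ker\gamma_0$. Over a small disc $\Delta$ around $0$, we have ring homomorphisms
\[
H^*(Z_0,\bC)\cong H^*(Z_\Delta,\bC)\longrightarrow H^0(\Delta,R^*\pi_*\sO_Z).
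\]
These provide the required extensions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pencils}]
The manifolds $X$ and $X'$ are joined by a chain of stable families over smooth connected curves. By Proposition \ref{prop:tori}, there is a dimension preserving bijection between $\mathcal A(X)$ and $\mathcal A(X')$.

By Green--Lazarsfeld and Beauville \cite{GL,Be}, the positive dimensional irreducible components of $V(X)$ through the origin are exactly the subtori $f^*\Pic^0(C)$. Here $f\colon X\to C$ runs over the surjective morphisms with connected fibers onto smooth curves of genus at least two, and distinct fibrations give distinct subtori. So for $b\ge2$, the fibrations of $X$ over curves of genus $b$ correspond bijectively to the $b$-dimensional members of $\mathcal A(X)$. The same holds for $X'$, which proves the first assertion.

By Hodge symmetry, the Albanese dimension of a manifold is the largest $k$ for which $\bigwedge^kH^1(\sO)\to H^k(\sO)$ is nonzero. The second assertion therefore follows from Proposition \ref{prop:cup}.
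\end{proof}

\end{document}
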